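\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sd}{\mathsf{d}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Regular free boundaries in the Signorini problem]{A characterization of the regular free boundaries in the Signorini problem with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

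\begin{document}

\begin{abstract}
We determine which hypersurfaces occur as the regular part of the free boundary in the Signorini problem with variable coefficients. For $C^{0,\alpha}$ coefficients and $C^{1,\alpha}$ obstacles, $1/2<\alpha\le1$, they are exactly the $C^{1,\alpha-1/2}$ hypersurfaces. For the boundary problem with zero obstacle, they are exactly the vanishing Reifenberg flat hypersurfaces if the coefficients are continuous, the $C^{1,\alpha}$ ones if the coefficients are $C^{0,\alpha}$, $0<\alpha<1$, and those with normal in the Zygmund class if the coefficients are Lipschitz. We also confirm a conjecture of Koch, R\"uland and Shi on the optimal gain of regularity over the right-hand side.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

\subsection{Statement of the problem and main assumptions}
This paper determines the exact regularity of the free boundary near regular points in the Signorini problem with variable coefficients. For Lipschitz coefficients and a $C^{1,1}$ obstacle, Garofalo, Petrosyan and Smit Vega Garcia \cite{GPS} showed that this part of the free boundary is $C^{1,\beta}$ for some $\beta>0$. We treat the whole range of coefficients from Lipschitz down to merely continuous. Each of our regularity theorems comes with a converse, which says that every hypersurface with the stated regularity is a free boundary. The two main tools are a linearization estimate with an explicit error (Proposition~\ref{P:lin}) and a gluing construction (Lemma~\ref{L:glue}).

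Let $n\ge3$, $B_1'=B_1\cap\{x_n=0\}$ and $B_1^\pm=B_1\cap\{\pm x_n>0\}$. Let $A(x)=[a_{ij}(x)]$ be symmetric, uniformly elliptic and continuous on $\overline{B_1}$, let $\vf\in C^1(B_1')$, and let $f\in L^\infty(B_1)$. A function $u\in W^{1,2}(B_1)$ solves the \emph{interior problem} if $u\ge\vf$ on $B_1'$ and
\begin{equation}\label{VI}
\int_{B_1}\big(\langle A\nabla u,\nabla\phi\rangle+f\phi\big)\ge0
\end{equation}
for all $\phi\in W^{1,2}(B_1)$ with compact support and $u+\phi\ge\vf$ on $B_1'$. In the \emph{boundary problem}, $u$ is defined in $B_1^+$ and the integral is taken over $B_1^+$. The \emph{coincidence set} is $\Lambda(u)=\{x\in B_1'\mid u=\vf\}$, and the \emph{free boundary} $\Gamma(u)$ is its relative boundary in $B_1'$. We work in two settings.
\begin{itemize}
\item[(G)] \emph{The general setting.} The function $u$ solves the interior or the boundary problem with $A\in C^{0,\alpha}$, $\vf\in C^{1,\alpha}$ and $f\in L^\infty$, where $\frac12<\alpha\le1$. We put $\kappa_0=1+\alpha$.
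\item[(H)] \emph{The homogeneous setting.} The function $u$ solves the boundary problem with $\vf=0$, $f=0$ and continuous $A$. We put $\kappa_0=2$.
\end{itemize}
The setting of \cite{GPS} is (G) with $\alpha=1$.

\subsection{Main results}
No monotone frequency is available for continuous coefficients, so we classify free boundary points by growth.

\begin{dfn}
The \emph{vanishing order} of $u$ at $x_0\in\Gamma(u)$ is
\[
\kappa(x_0)=\liminf_{r\to0}\frac{\log\sup_{B_r'(x_0)}(u-\vf)}{\log r}.
\]
The \emph{regular set} is $\Gamma_{3/2}(u)=\{x_0\in\Gamma(u)\mid\kappa(x_0)=3/2\}$.
\end{dfn}

The points called regular in \cite{GPS} belong to this set, because their $3/2$-homogeneous blowups are nonzero \cite[Proposition 7.3]{GPS}.

We write $x'=(x'',x_{n-1})$. The \emph{subgraph} of a function $g$ is the set $\{x_{n-1}\le g(x'')\}$. We say that a closed set $E\subset\R^{n-1}$ with $0\in\D E$ is \emph{realized} by a class of problems if one of them has a solution $u$ in some ball $B_R$, or half-ball $B_R^+$, with
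\[
\Lambda(u)=E\cap B_R'\quad\text{and}\quad\Gamma(u)=\Gamma_{3/2}(u).
\]
In the converse statements below we always assume $g(0)=0$. Our first theorem contains the sharp form of the main result of \cite{GPS}.

\begin{theo}\label{T:G}
Let $\frac12<\alpha\le1$.
\begin{itemize}
\item[(a)] In the setting \textup{(G)}, let $x_0\in\Gamma(u)$ and $\kappa(x_0)<1+\alpha$. Then, near $x_0$, we have $\Gamma(u)=\Gamma_{3/2}(u)$, and after a rotation $\Lambda(u)$ is the subgraph of a function $g\in C^{1,\alpha-1/2}$.
\item[(b)] The subgraph of every $g\in C^{1,\alpha-1/2}$ is realized by the interior problem with $A\in C^{0,\alpha}$, $\vf=0$ and $f=0$.
\item[(c)] The interior problem with $A\in C^{0,1/2}$, $\vf=0$ and $f=0$ realizes a set whose boundary has no tangent plane at the origin.
\end{itemize}
\end{theo}

The loss of half a derivative is caused by the linear part of $u$ at $x_0$, which does not solve the equation. In the setting (H) there is no such loss. Call a function $\om:(0,\infty)\to(0,\infty)$ an \emph{admissible modulus} if it is nondecreasing, $\om(0+)=0$, and $\om(r)/r^\beta$ is nonincreasing for some $\beta\in(0,1)$. We write $A\in C^\om$ if $|A(x)-A(y)|\le C\om(|x-y|)$. Every bounded modulus $\om_0$ is dominated by the admissible modulus $\sup_{t\ge1}t^{-1/2}\om_0(tr)$, which satisfies the Dini condition if $\om_0$ does.

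\begin{dfn}
A closed set $E\subset\R^{n-1}$ is \emph{$\om$-flat} at $x_0\in\D E$ if there are $C,r_0>0$ with the following property. For all $y\in\D E\cap B'_{r_0}(x_0)$ and $0<r<r_0$ there is a unit vector $\nu=\nu_{y,r}$ such that, inside $B_r'(y)$,
\begin{equation}\label{flat}
\{\langle x'-y,\nu\rangle\le-Cr\om(r)\}\subset E\subset\{\langle x'-y,\nu\rangle\le Cr\om(r)\}.
\end{equation}
We call $E$ \emph{vanishing Reifenberg flat} at $x_0$ if this holds for some admissible $\om$.
\end{dfn}

\begin{theo}\label{T:H}
Let $\om$ be an admissible modulus.
\begin{itemize}
\item[(a)] In the setting \textup{(H)} with $A\in C^\om$, let $x_0\in\Gamma(u)$ and $\kappa(x_0)<2$. Then $\Gamma(u)=\Gamma_{3/2}(u)$ near $x_0$, and $\Lambda(u)$ is $\om$-flat at $x_0$.
\item[(b)] Every set that is $\om$-flat at $0$ is realized in the setting \textup{(H)} with $A\in C^\om$.
\end{itemize}
\end{theo}

\begin{cor}\label{C:H}
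In the setting \textup{(H)} the following hold.
\begin{itemize}
\item[(i)] The sets realized with continuous coefficients are exactly those that are vanishing Reifenberg flat at $0$.
\item[(ii)] For $0<\alpha<1$, the sets realized with $C^{0,\alpha}$ coefficients are exactly those that coincide near $0$, up to a rotation, with a $C^{1,\alpha}$ subgraph.
\item[(iii)] For admissible $\om$, the regular set is a $C^1$ hypersurface for all solutions with $A\in C^\om$ if and only if $\int_0^1\om(r)\,dr/r<\infty$.
\end{itemize}
\end{cor}

Part (ii) fails for $\alpha=1$. For $s>1$, write $g\in\cC^s_*$ if on every small ball, of radius $r$, the function $g$ is within $Cr^s$ of a polynomial of degree at most $\lfloor s\rfloor$. This is the H\"older--Zygmund class, see \cite{Kr}. For noninteger $s$ it equals $C^{\lfloor s\rfloor,s-\lfloor s\rfloor}$. The condition $g\in\cC^2_*$ means that
\[
|\nabla g(x+z)+\nabla g(x-z)-2\nabla g(x)|\le C|z|.
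\]
It makes $\nabla g$ log-Lipschitz, and it is satisfied by $x_1^2\log|x_1|\notin C^{1,1}$.

\begin{theo}\label{T:Lip}\mbox{}
\begin{itemize}
\item[(a)] In the setting \textup{(H)} with $A\in C^{0,1}$, let $x_0\in\Gamma(u)$ and $\kappa(x_0)<2$. Then, near $x_0$ and after a rotation, $\Lambda(u)$ is the subgraph of a function $g\in\cC^2_*$.
\item[(b)] The subgraph of every $g\in\cC^2_*$ is realized in the setting \textup{(H)} with $A\in C^{0,1}$.
\end{itemize}
\end{theo}

Our construction works at every order of smoothness.

\begin{theo}\label{T:f}
Let $s\ge\frac32$ and $g\in\cC^s_*$. The subgraph of $g$ is realized by the boundary problem with $A=I$, $\vf=0$ and a bounded right-hand side $f$. If $s=k+\gamma+\frac32$, with an integer $k\ge0$ and $0<\gamma\le1$, one can take $f\in C^{k,\gamma}(\overline{B_R^+})$.
\end{theo}

For the Laplacian, the $C^{1,\beta}$ regularity of the regular set is due to Athanasopoulos, Caffarelli and Salsa \cite{ACS}. Its smoothness and analyticity were proved in \cite{DS2} and \cite{KPS}, and obstacles of finite smoothness above $C^{5/2}$ are treated in \cite{AR}. For variable coefficients, the work closest to ours is the following.

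Koch, R\"uland and Shi \cite{KRS1,KRS2} consider $A\in W^{1,p}$, $p>n$. In the setting (H) they obtain $C^{1,1-n/p}$ free boundaries, and $C^{1,\gamma}$ for all $\gamma<1$ when $A$ is Lipschitz \cite[Theorem 1]{KRS2}. Theorem~\ref{T:Lip} settles this endpoint. For the boundary problem, the case $\alpha=1$ of Theorem~\ref{T:G}(a) is contained in \cite[Theorem 2]{KRS2}. That theorem shows that the free boundary gains three halves of a derivative over $f$, and its authors conjecture that this gain is optimal. Theorem~\ref{T:f} confirms the conjecture. It also shows that, when $s$ is an integer, the gain cannot hold in the classical space $C^s$.

For $A\in C^{0,\alpha}$, R\"uland and Shi \cite{RS} prove that the regular set is $C^{1,\gamma}$ for an unspecified $\gamma>0$, assuming $\alpha>1/2$ in the interior problem. Jeon, Petrosyan and Smit Vega Garcia \cite{JPS} obtain the same conclusion for all $\alpha>0$, even for almost minimizers, when $\vf=0$ and the solution is quasisymmetric. Theorem~\ref{T:G} and Corollary~\ref{C:H}(ii) give the optimal exponents for solutions. Theorem~\ref{T:G}(c) shows that the hypothesis $\alpha>1/2$ in \cite{RS} cannot be relaxed, and that some symmetry hypothesis is needed in \cite{JPS}.

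We know of no earlier result on the regular set for coefficients that are not H\"older continuous. In the classical obstacle problem, the corresponding roles of the Dini condition and of Reifenberg flatness were found by Blank \cite{Bl}, see also \cite{BH}. We do not treat discontinuous coefficients, such as the VMO coefficients of \cite{BH}, nor the nonregular part of the free boundary.

We now outline the proofs. The regularity statements are proved by linearizing around the $3/2$-homogeneous solution, an idea that Andersson \cite{An} introduced for this problem and that is also used in \cite{RS}. We replace the compactness argument of these papers, and the epiperimetric inequality used in \cite{GPS,RS}, by two explicit barriers. They show that a solution for the Laplacian which is $\ve$-close to the model agrees with its linearization up to an error $C\ve^{4/3}$. A Campanato iteration then transfers the modulus of continuity of $A$ to the free boundary without loss. The explicit power of $\ve$ is what allows the second order expansion in Theorem~\ref{T:Lip}. For the converse statements we glue local models on a Whitney cover and absorb the error into the coefficients. The higher order models are formal expansions of the kind used by De Silva and Savin \cite{DS1}.

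\subsection{Structure of the paper}
\begin{itemize}
\item Section~\ref{S:not} lists the known results that we use and reduces both settings to one variational inequality for even functions.
\item Section~\ref{S:reg} shows that a solution is close to the model at some scale around each point with $\kappa(x_0)<\kappa_0$.
\item Section~\ref{S:lin} contains the linearization estimate.
\item Section~\ref{S:flat} iterates it and proves Theorems~\ref{T:G}(a) and~\ref{T:H}(a).
\item Section~\ref{S:zyg} proves Theorem~\ref{T:Lip}(a).
\item Section~\ref{S:conv} constructs solutions with a prescribed free boundary and completes all the proofs.
\end{itemize}

\section{Notation and preliminaries}\label{S:not}

\subsection{Basic notation}
We identify $\R^{n-1}$ with the \emph{thin space} $\{x_n=0\}$ and put $B_r'(y)=B_r(y)\cap\R^{n-1}$. Orthogonal maps of $\R^{n-1}$ are extended to $\R^n$ by fixing $e_n$. We let $\sR x=(x',-x_n)$ and call $v$ \emph{even} if $v\circ\sR=v$. We use the averaged norm
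\[
\|v\|_r=\Big(\frac1{|B_r|}\int_{B_r}v^2\Big)^{1/2}.
\]
A \emph{$\Delta$-solution} is a solution of the interior problem with $A=I$, $\vf=0$ and $f=0$. For a nonconstant affine function $\ell$ on $\R^{n-1}$, the \emph{profile}
\[
h_\ell(x)=\Re\big(\ell(x')+i|\nabla\ell|\,|x_n|\big)^{3/2}
\]
is an even $\Delta$-solution with trace $(\ell^+)^{3/2}$. With $\zeta=x_{n-1}+i|x_n|$ we set
\[
h=\Re\zeta^{3/2},\qquad U=\Re\zeta^{1/2},\qquad\Lambda_0=\{x_{n-1}\le0,\ x_n=0\}.
\]
The space $\cL(B)$ consists of the continuous even functions in a ball $B$ that vanish on $\Lambda_0$ and are harmonic in $B\setminus\Lambda_0$. If $W\in\cL(B)$, then $|W|$ is subharmonic.

The space $\cP_k$ consists of the functions $Q=U\,p(x'',x_{n-1},|\zeta|)$ that are harmonic off $\Lambda_0$, where $p$ is a polynomial of degree at most $k$. For such $Q$ we define the polynomial
\[
\tau Q(x'')=p(x'',0,0).
\]
The space $\cP_k$ is finite-dimensional and contained in $C^{0,1/2}_{\rm loc}$. It is invariant under dilations and under rigid motions in the variables $x''$.

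In the statements of the lemmas and propositions of Sections~\ref{S:not}--\ref{S:flat}, constants depend only on $n$ and on the exponent $\beta$ of Definition~\ref{D:S}, unless we indicate otherwise.

\subsection{Summary of known results}
We use four facts.
\begin{itemize}
\item[(K1)] A $\Delta$-solution $w$ is continuous, superharmonic, and harmonic off $\Lambda(w)$. Hence $(w_1-w_2)^\pm$ are subharmonic for any two $\Delta$-solutions. An $L^2_{\rm loc}$ limit of $\Delta$-solutions is a $\Delta$-solution. See \cite[Chapter 9]{PSU} for the basic theory. Moreover, $\|\nabla w\|_r$ is nondecreasing in $r$ \cite[Proposition 4.1]{JPS}.
\item[(K2)] Let $w$ be an even $\Delta$-solution in $\R^n$ with $\Gamma(w)\ne\emptyset$ and $\|w\|_R\le R^\kappa$ for $R\ge1$, where $\kappa<2$. Then $w$ is a profile. See \cite[Section 2.1]{RS}; this also follows from the classification in \cite{ACS}.
\item[(K3)] For bounded $W\in\cL(B_1)$ and $k\ge0$ there is $\Pi_kW\in\cP_k$ such that
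\[
|W-\Pi_kW|\le C_k\sup|W|\,|x|^{k+3/2}\quad\text{in }B_{1/2}.
\]
See \cite[Theorem 4.5]{DS1}. It follows that $\Pi_kW$ is unique, that it is linear in $W$, and that $\|\Pi_kW\|_1\le C_k\sup|W|$.
\item[(K4)] In the setting (G), solutions of the interior problem have locally bounded gradients \cite[Theorem 1]{RS}. To apply that theorem, one writes $f$ as the divergence of a H\"older continuous field.
\end{itemize}

\subsection{Reduction to even solutions}
Let $F$ be a bounded vector field. An \emph{even solution} with data $(A,F)$ in a ball $B$ centered on the thin space is an even function $v\in W^{1,2}(B)$, nonnegative on the thin space, such that
\begin{equation}\label{even}
\int_B\langle A\nabla v+F,\nabla\phi\rangle\ge0
\end{equation}
for all compactly supported $\phi\in W^{1,2}(B)$ with $v+\phi\ge0$ on the thin space. Adding a constant vector to $F$ does not change \eqref{even}. For $r,d>0$, the function $v(rx)/d$ has data $\big(A(rx),\frac rdF(rx)\big)$.

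\begin{lemma}\label{L:red}
Let $u$ be as in \textup{(G)} or \textup{(H)}. Suppose $A\in C^\om$, where $\om$ is admissible or $\om(r)=r$; in the setting \textup{(G)} take $\om(r)=r^\alpha$. Near any $x_0\in B_1'$ there is an even solution $v$ which equals $u-\vf$ on the thin space and whose data $(\tilde A,F)$ satisfy
\begin{equation}\label{data}
\begin{gathered}
\tilde A(y)\sR=\sR\tilde A(y),\qquad|\tilde A(x)-\tilde A(y)|\le K\om(|x-y|),\\
|F(x)-F(y)|\le K|x-y|^\alpha
\end{gathered}
\end{equation}
for all $x$ and all $y$ in the thin space. Here $K$ depends on $u$ and its data, and $F=0$ in the setting \textup{(H)}.
\end{lemma}

\begin{proof}
We first use a change of variables that goes back to Uraltseva, see \cite[Section 1.1]{RS}. Let $b=(a_{1n},\dots,a_{n-1,n})/a_{nn}$ on the thin space, and let $b_t$ be its mollification at scale $t$. Then $|b_t-b|+t|\nabla_{x',t}b_t|\le C\om(t)$. Hence
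\[
\Phi(x)=\big(x'+x_nb_{|x_n|}(x'),\,x_n\big)
\]
is a $C^1$ diffeomorphism near $x_0$. It fixes the thin space pointwise, and $|D\Phi(x)-D\Phi(y)|\le C\om(|x-y|)$ for thin $y$. The function $u\circ\Phi$ solves the same problem with matrix $(\det D\Phi)\,D\Phi^{-1}(A\circ\Phi)D\Phi^{-T}$ and right-hand side $(\det D\Phi)\,f\circ\Phi$. On the thin space, $D\Phi^Te_n=e_n$ and $D\Phi\,e_n=Ae_n/a_{nn}$, so $e_n$ is an eigenvector of the new matrix. We may therefore assume that $A$ satisfies the first line of \eqref{data}.

Extend $\vf$ independently of $x_n$ and put
\[
v_1=u-\vf,\qquad F_1=A\nabla\vf-e_n\int_0^{x_n}f(x',t)\,dt.
\]
Then $v_1$ satisfies \eqref{even} with data $(A,F_1)$, the integral being over the upper half-ball for the boundary problem. The field $F_1$ satisfies the second line of \eqref{data}, and $\sR F_1=F_1$ on the thin space. For the boundary problem it remains to extend $v_1$ evenly and to set $A(\sR x)=\sR A(x)\sR$ and $F_1(\sR x)=\sR F_1(x)$.

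For the interior problem, let $\tilde A(x)=A(x',0)$ and $F_2=F_1+(A-\tilde A)\nabla v_1$. By (K4), $|F_2-F_1|\le C|x_n|^\alpha$. The function $v_1$ satisfies \eqref{even} with data $(\tilde A,F_2)$, and $v_1\circ\sR$ satisfies it with data $(\tilde A,\sR F_2\circ\sR)$. The two functions have the same trace, hence the same admissible $\phi$. Averaging the two inequalities, we can take $v=\frac12(v_1+v_1\circ\sR)$ and $F=\frac12(F_2+\sR F_2\circ\sR)$.
\end{proof}

From now on we write $A$ for $\tilde A$. For $y$ in the thin space, the matrix $T_y=A(y)^{1/2}$ commutes with $\sR$. So the \emph{normalization of $v$ at $y$},
\[
v_y(x)=v(y+T_yx),
\]
is an even solution. Its data are $T_y^{-1}A(y+T_yx)T_y^{-1}$ and $T_y^{-1}\big(F(y+T_yx)-F(y)\big)$, which equal $I$ and $0$ at the origin.

\begin{lemma}\label{L:comp}
There is $\delta_0>0$ with the following property. Let $v$ be an even solution in $B_1$ with $\delta=\sup|A-I|\le\delta_0$.
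\begin{itemize}
\item[(a)] There is an even $\Delta$-solution $w$ in $B_{3/4}$ with $\|v-w\|_{3/4}\le C(\delta\|v\|_1+\sup|F|)$.
\item[(b)] We have $\|v\|_{C^{0,1/2}(B_{1/2})}\le C(\|v\|_1+\sup|F|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Testing with $-\eta^2v$, for a cutoff $\eta$, gives $\|\nabla v\|_{3/4}\le C(\|v\|_1+\sup|F|)$. Given a ball $B\subset B_{3/4}$, let $w$ be the $\Delta$-solution in $B$ with the boundary values of $v$. Test the inequality for $v$ with $w-v$, test the one for $w$ with $v-w$, and add. This gives
\begin{equation}\label{energy}
\int_B|\nabla(v-w)|^2\le\int_B|(A-I)\nabla v+F|^2.
\end{equation}
For $B=B_{3/4}$ the function $w$ is even by uniqueness, and (a) follows from Poincar\'e's inequality.

If $B=B_r(y)$ is centered on the thin space or disjoint from it, then \eqref{energy} and (K1) give, for $\rho<r$,
\[
\int_{B_\rho(y)}|\nabla v|^2\le C\big((\rho/r)^n+\delta^2\big)\int_{B_r(y)}|\nabla v|^2+Cr^n\sup|F|^2.
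\]
For small $\delta_0$, the standard iteration of this inequality and Morrey's lemma give (b).
\end{proof}

\section{Regular free boundary points}\label{S:reg}

In this section we show that closeness to a profile determines the coincidence set away from the edge of the profile. We then show that such closeness occurs around every point with $\kappa(x_0)<\kappa_0$. We start with a standard barrier.

\begin{lemma}\label{L:bar}
Let $w$ be a $\Delta$-solution near $\overline{B_s}$, and let $c>0$. If $w\le-c|x_n|+cs/n$ on $\D B_s$, then $w(0)=0$.
\end{lemma}

\begin{proof}
The function $\frac c{ns}\big(|x'|^2-(n-1)x_n^2\big)$ is a $\Delta$-solution. On $\D B_s$ it equals $\frac c{ns}(s^2-nx_n^2)\ge cs/n-c|x_n|$. By (K1) it dominates $w$ in $B_s$.
\end{proof}

For rough coefficients we replace this barrier by an iteration.

\begin{lemma}\label{L:contact}
There is $\delta_1>0$ with the following property. Let $v$ be an even solution in $B_1$ such that
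\[
|A-I|\le\delta_1,\qquad\big\|v+|x_n|\big\|_1\le\delta_1,\qquad|F(x)-F(y)|\le\delta_1|x-y|^{1/2}
\]
for $x\in B_1$ and $y\in B_1'$. Then $v=0$ on $B'_{1/2}$.
\end{lemma}

\begin{proof}
We may pass to $2v(y+x/2)$, with $y\in B'_{1/2}$, and subtract $F(y)$ from $F$. So it suffices to find $0<\delta\le\ve$ such that the conditions
\begin{equation}\label{cont}
|A-I|\le\delta,\qquad|F(x)|\le\delta|x|^{1/2},\qquad\big\|v+|x_n|\big\|_1\le\ve
\end{equation}
imply $v(0)=0$.

Take $w$ from Lemma~\ref{L:comp}(a). Since $-|x_n|$ is a $\Delta$-solution, (K1) gives $\big|w+|x_n|\big|\le C\ve$ in $B_{1/2}$. For small $\ve$, Lemma~\ref{L:bar} shows that $w=0$ on $B'_{1/4}$. The odd reflection of $w+x_n$ from $B^+_{1/4}$ is therefore harmonic. Hence $\big|w+c|x_n|\big|\le C\ve|x|^2$ in $B_{1/8}$ for some $c$ with $|c-1|\le C\ve\le\frac12$. Choosing first $\rho\le\frac18$ and then $\delta/\ve$ small, we obtain
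\[
\big\|v+c|x_n|\big\|_\rho\le C\ve\rho^2+C\delta\rho^{-n/2}\le\tfrac12\ve\rho.
\]
Thus $v(\rho x)/(c\rho)$, whose field is $F(\rho x)/c$, satisfies \eqref{cont} again. Iterating gives $\|v\|_{\rho^k}\le C(2\rho)^k$, and so $v(0)=0$.
\end{proof}

\begin{dfn}\label{D:S}
Fix $\beta\in(0,1)$, and let $\mu$ be an admissible modulus with $\mu(r)/r^\beta$ nonincreasing. We write $v\in\cS(\mu)$ if $v$ is an even solution in $B_1$ whose data satisfy the following conditions.
\begin{itemize}
\item[(i)] $A(0)=I$, $F(0)=0$, and $A$ commutes with $\sR$ on $B_1'$.
\item[(ii)] For $x\in B_1$ and $y\in B_1'$,
\[
|A(x)-A(y)|\le\mu(|x-y|),\qquad|F(x)-F(y)|\le|x-y|^{1/2}\mu(|x-y|).
\]
\item[(iii)] Either $F=0$ or $\mu(r)=\mu(1)r^\beta$.
\end{itemize}
\end{dfn}

\begin{cor}\label{C:nondeg}
For each $\rho\in(0,1)$ there is $\delta_\rho>0$ with the following property. Let $v\in\cS(\mu)$ with $\mu(1)\le\delta_\rho$ and $\|v-h_\ell\|_1\le\delta_\rho$, where $|\nabla\ell|=1$ and $\rho\le|\ell(0)|\le2$. Then, on a thin neighborhood of the origin, $v>0$ if $\ell(0)>0$, and $v=0$ if $\ell(0)<0$.
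\end{cor}

\begin{proof}
The difference $v-h_\ell$ is small in $L^2$ and bounded in $C^{0,1/2}(B_{1/2})$. Hence it is uniformly small near $0$. If $\ell(0)>0$, then $h_\ell(0)\ge\rho^{3/2}$, and the claim follows.

If $\ell(0)<0$, then $h_\ell=-c|x_n|+O(\rho^{-1/2}|x|^2)$ in $B_{\rho/2}$, with $c=\frac32|\ell(0)|^{1/2}$. Lemma~\ref{L:contact} applies to $v(sx)/(cs)$ if we choose first $s$ and then $\delta_\rho$ small, depending on $\rho$.
\end{proof}

\begin{prop}\label{P:blow}
Let $v$ be as in Lemma~\ref{L:red}, with $\om$ admissible in the setting \textup{(H)}. Let $x_0\in\Gamma(v)$ and $\kappa(x_0)<\kappa_0$. For every $\ve>0$ there are $r,d>0$ such that, after a rotation of the thin space, $\tilde v(x)=v_{x_0}(rx)/d$ satisfies
\[
\tilde v\in\cS(\mu),\qquad\|\tilde v-h\|_1\le\ve=\mu(1).
\]
Here $\mu(t)=\ve t^{\alpha-1/2}$ in the setting \textup{(G)}, and $\mu(t)=\ve\om(rt)/\om(r)$ in the setting \textup{(H)}.
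\end{prop}

\begin{proof}
Write $v$ for $v_{x_0}$, and fix $\kappa$ with $\kappa(x_0)<\kappa<\kappa_0$. By Lemma~\ref{L:comp}(b), there is $r_0>0$ such that
\[
\sup_{B_{r/2}}|v|\le C(\|v\|_r+Kr^{\kappa_0})\quad\text{for }r\le r_0.
\]
Hence $r^{-\kappa}\|v\|_r$ is unbounded as $r\to0$. Let $r_j$ be a maximum point of this function on $[r_0/j,r_0]$, and put $d_j=\|v\|_{r_j}$. Then $r_j\to0$ and $r_j^{-\kappa}d_j\to\infty$. The functions $v_j(x)=v(r_jx)/d_j$ satisfy
\[
\|v_j\|_1=1,\qquad\|v_j\|_R\le R^\kappa\quad\text{for }1\le R\le r_0/r_j.
\]
By \eqref{data}, their data satisfy, for thin $y$,
\begin{equation}\label{dataj}
|A_j(x)-A_j(y)|\le C\om(r_j|x-y|),\qquad|F_j(x)-F_j(y)|\le o(1)|x-y|^\alpha,
\end{equation}
with $F_j=0$ in the setting (H).

By Lemma~\ref{L:comp} and (K1), a subsequence converges locally uniformly to an even $\Delta$-solution $w$. It satisfies $w(0)=0$, $\|w\|_1=1$ and $\|w\|_R\le R^\kappa$ for $R\ge1$. If $\Gamma(w)=\emptyset$, then $w$ vanishes on the thin space, and odd reflection gives $w=-c|x_n|$ with $c>0$. Otherwise (K2) gives $w=h_\ell$ with $\ell(0)\le0$.

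Unless $w=h_\ell$ with $\ell(0)=0$, we therefore have $w=-c|x_n|+O(|x|^2)$ near the origin, with $c>0$. Lemma~\ref{L:contact} then applies to $v_j(sx)/(cs)$ for small $s$ and large $j$, and this contradicts $0\in\Gamma(v)$. So $w$ is a positive multiple of a rotation of $h$. By \eqref{dataj}, the same multiple and rotation of $v_j$ has the required properties for large $j$.
\end{proof}

\section{A linearization estimate for the Signorini problem}\label{S:lin}

In this section we prove that a solution close to $h$ is well approximated by an element of $h+\cL$. We first identify $\cP_1$ with the tangent space to the family of profiles. For an affine function $m(x')=m_0(x'')+\lambda x_{n-1}$, put
\[
[m]=\sup_{B_1'}|m|,\qquad h'[m]=\tfrac32(m_0U+\lambda h).
\]

\begin{lemma}\label{L:tangent}
The map $m\mapsto h'[m]$ is an isomorphism from the affine functions onto $\cP_1$, and $\tau h'[m]=\frac32m_0$. If $[m]\le\frac12$, then
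\begin{equation}\label{tangent}
\big|h_{x_{n-1}+m}-h-h'[m]\big|\le C[m]^{3/2}\quad\text{in }B_1.
\end{equation}
\end{lemma}

\begin{proof}
We have $h=U(2x_{n-1}-|\zeta|)$. So the functions $U,x_1U,\dots,x_{n-2}U,h$ and $|\zeta|U$ form a basis of the products $Up$ with $\deg p\le1$. All but the last are harmonic off $\Lambda_0$, and the last is not. This proves the first sentence.

For $\ell=x_{n-1}+m$ we have $\ell+i|\nabla\ell||x_n|=\zeta+(m_0+\lambda\zeta)+O([m]^2)$. Now \eqref{tangent} follows because $z\mapsto z^{3/2}$ is $C^{1,1/2}$ on the closed upper half-plane.
\end{proof}

\begin{lemma}\label{L:lin}
Let $w$ be an even $\Delta$-solution in $B_{1/2}$ with $|w-h|\le\ve$. Then there is $W\in\cL(B_{1/4})$ such that $|W|\le\ve$ and $|w-h-W|\le C\ve^{4/3}$ in $B_{1/4}$.
\end{lemma}

\begin{proof}
We may assume that $\ve$ is small, since otherwise $W=0$ works. Put $\phi=w-h$ and $s=(n\ve)^{2/3}$.

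\medskip\noindent\emph{Step 1.} We locate the free boundary. At thin points with $x_{n-1}\ge s$ we have $w\ge s^{3/2}-\ve>0$. So $\phi$ is harmonic off the set
\[
\Sigma=\{x_{n-1}\le s,\ x_n=0\}.
\]
Next let $y\in B'_{7/16}$ with $y_{n-1}\le-2s$. In $\overline{B_s(y)}$ we have $|\zeta|\ge s$ and $\vartheta:=\pi-\arg\zeta\in[0,\pi/6]$. Hence
\[
h=-|\zeta|^{3/2}\sin(3\vartheta/2)\le-|\zeta|^{3/2}\sin\vartheta\le-s^{1/2}|x_n|.
\]
Lemma~\ref{L:bar} with $c=s^{1/2}$ gives $w(y)=0$, that is, $\phi(y)=0$.

\medskip\noindent\emph{Step 2.} We bound $\phi$ on $\Sigma$. The function
\[
b(x)=|x'|^2-(n-1)x_n^2+2nU(x)
\]
is harmonic off $\Lambda_0$ and nonnegative on $\Lambda_0$. In $B_1$ we have $2U\ge|x_n||\zeta|^{-1/2}\ge x_n^2$, so $b\ge|x|^2$ there.

Let $z\in\Sigma\cap\overline{B_{1/4}}$ with $z_{n-1}\ge-2s$. Put $y=(z'',-2s,0)$ and $b_y=64\ve\,b(\cdot-y)$. The function $|\phi|$ is subharmonic and bounded by $\ve$, and it vanishes on $(y+\Lambda_0)\cap B_{1/8}(y)$ by Step 1. The maximum principle gives
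\begin{equation}\label{by}
|\phi|\le b_y\quad\text{in }B_{1/8}(y).
\end{equation}
Since $|z-y|\le3s$, we have $b_y(z)\le\eta:=C\ve s^{1/2}$. Together with Step 1, this shows that $|\phi|\le\eta$ on $\Sigma\cap\overline{B_{1/4}}$.

\medskip\noindent\emph{Step 3.} The domain $B_{1/4}\setminus\Lambda_0$ is regular for the Dirichlet problem. Let $W$ be the harmonic function in it with the continuous boundary values $(\operatorname{sgn}\phi)(|\phi|-\eta)^+$. These values vanish on $\Lambda_0$. So $W\in\cL(B_{1/4})$ and $|W|\le\ve$.

With $y$ and $z$ as in Step 2, we have $|W|\le b_y$ on the boundary of $(B_{1/4}\cap B_{1/8}(y))\setminus\Lambda_0$. On $\D B_{1/4}$ this follows from \eqref{by}, on $\D B_{1/8}(y)$ from $|W|\le\ve$, and on $\Lambda_0$ from $W=0$. Hence $|W(z)|\le b_y(z)\le\eta$, and so $|W|\le\eta$ on $\Sigma\cap\overline{B_{1/4}}$.

The function $\phi-W$ is harmonic in $B_{1/4}\setminus\Sigma$ and is bounded by $2\eta$ on the boundary of this set. Therefore $|\phi-W|\le2\eta=C\ve^{4/3}$ in $B_{1/4}$.
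\end{proof}

\begin{prop}[Linearization]\label{P:lin}
Let $0<\delta\le\ve\le\delta_0$. Let $v$ be an even solution in $B_1$ with $|A-I|\le\delta$, $|F|\le\delta$ and $\|v-h\|_1\le\ve$. Then there is $W\in\cL(B_{1/4})$ such that
\[
|W|\le C\ve,\qquad\|v-h-W\|_{1/4}\le C(\delta+\ve^{4/3}).
\]
\end{prop}

\begin{proof}
Lemma~\ref{L:comp}(a) gives $w$ with $\|v-w\|_{3/4}\le C\delta$. By (K1), $|w-h|\le C\ve$ in $B_{1/2}$. Apply Lemma~\ref{L:lin} to $w$.
\end{proof}

\section{Flatness of the regular part of the free boundary}\label{S:flat}

We now iterate Proposition~\ref{P:lin} around a fixed point of the thin space. We do not assume that this point lies on the free boundary, and this is what yields both inclusions in \eqref{flat}.

\begin{lemma}\label{L:step}
There is $\ve_1>0$ with the following property. Let $0<\rho\le\frac1{32}$ and $0<\delta\le\ve\le\ve_1$. Let $v$ be an even solution in $B_1$ with $|A-I|\le\delta$, $|F|\le\delta$ and $\|v-h_\ell\|_1\le\ve$, where $|\nabla\ell|=1$ and $|\ell(0)|\le\rho$. Then there is an affine function $\hat\ell$ with $[\hat\ell-\ell]\le C\ve$ and
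\[
\|v-h_{\hat\ell}\|_\rho\le C\rho^{5/2}\ve+C\rho^{-n/2}(\delta+\ve^{4/3}).
\]
\end{lemma}

\begin{proof}
Rotate so that $\nabla\ell=e_{n-1}$, and let $y=-\ell(0)e_{n-1}$. Apply Proposition~\ref{P:lin} to $\tilde v(x)=2^{3/2}v(y+x/2)$, with $C\delta$ and $C\ve$ in place of $\delta$ and $\ve$. By (K3) and Lemma~\ref{L:tangent}, $\Pi_1W=h'[m]$ for some $m$ with $[m]\le C\ve$, and
\[
|h+W-h_{x_{n-1}+m}|\le C\ve|x|^{5/2}+C\ve^{3/2}\quad\text{in }B_{1/8}.
\]
Hence $\|\tilde v-h_{x_{n-1}+m}\|_{4\rho}$ satisfies the stated bound. Since $B_\rho\subset B_{2\rho}(y)$, the lemma follows by scaling back.
\end{proof}

\begin{prop}\label{P:iter}
There are $\ve_0,C>0$ with the following property. Let $v\in\cS(\mu)$ with $\ve:=\mu(1)\le\ve_0$ and $\|v-h_\ell\|_1\le\ve$, where $|\nabla\ell|=1$ and $|\ell(0)|\le1$.
\begin{itemize}
\item[(i)] If $\ell(0)\ge C\ve$, then $v(0)>0$. If $\ell(0)\le-C\ve$, then $v(0)=0$.
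\item[(ii)] If $0\in\Gamma(v)$, there are linear functions $\ell_r$, $0<r\le1$, such that $a_r=|\nabla\ell_r|$ satisfies $a_1=1$ and
\begin{equation}\label{incr}
|\nabla\ell_t-\nabla\ell_r|\le C\mu(r)a_r\quad\text{for }r/2\le t\le r.
\end{equation}
Moreover, $v^r(x)=v(rx)/(a_rr)^{3/2}$ satisfies
\begin{equation}\label{close}
v^r\in\cS(3\mu(r\,\cdot)),\qquad\|v^r-h_{\ell_r/a_r}\|_1\le C\mu(r).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
We choose below a small $\rho$, then a large $M\ge3$, and then a small $\ve_0$. Put $r_k=\rho^k$ and $\mu_k=\mu(r_k)$. Starting from $\ell^0=\ell$, we construct affine functions $\ell^k$. With $a^k=|\nabla\ell^k|$ and $d_k=\ell^k(0)/a^k$, they will satisfy
\begin{gather}
\|v-h_{\ell^k}\|_{r_k}\le M\mu_k(a^kr_k)^{3/2},\label{ind1}\\
|\nabla\ell^{k+1}-\nabla\ell^k|\le CM\mu_ka^k,\qquad|d_{k+1}-d_k|\le CM\mu_kr_k.\label{ind2}
\end{gather}

\medskip\noindent\emph{Step 1: the construction.} Suppose that $\ell^0,\dots,\ell^k$ have been found, and let $v_k(x)=v(r_kx)/(a^kr_k)^{3/2}$. We claim that $v_k\in\cS(3\mu(r_k\,\cdot))$. This is clear if $F=0$. Otherwise $\sum_j\mu_j\le C_\rho\ve$, so \eqref{ind2} gives $\frac12\le a^k\le2$ for small $\ve_0$. The claim follows, because the field of $v_k$ is $(a^k)^{-3/2}r_k^{-1/2}F(r_kx)$.

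By \eqref{ind1}, $v_k$ is within $M\mu_k$ of the profile of $\ell^k(r_kx')/(a^kr_k)$. This affine function has unit gradient and takes the value $d_k/r_k$ at the origin. If $|d_k|>\rho r_k$, we stop. Otherwise Lemma~\ref{L:step} gives $\hat\ell$, and we put $\ell^{k+1}(x')=a^kr_k\hat\ell(x'/r_k)$. Then \eqref{ind2} holds, and
\[
\|v_k-h_{\hat\ell}\|_\rho\le\Big(C\rho^{5/2}M+C\rho^{-n/2}\big(3+M^{4/3}\ve_0^{1/3}\big)\Big)\mu_k\le\tfrac12M\rho^{3/2+\beta}\mu_k.
\]
The last inequality holds for suitable $\rho$, $M$ and $\ve_0$, because $\beta<1$. Since $\rho^\beta\mu_k\le\mu_{k+1}$ and $(a^{k+1}/a^k)^{3/2}\ge\frac12$, we obtain \eqref{ind1} for $k+1$. From now on $\rho$ and $M$ are absorbed into $C$.

\medskip\noindent\emph{Step 2: proof of \textup{(i)}.} Suppose that the construction stops at $k$. Then $\rho r_k<|d_k|\le2r_k$, by the hypothesis if $k=0$ and by \eqref{ind2} if $k\ge1$. So Corollary~\ref{C:nondeg} applies to $v_k$. On a thin neighborhood of $0$, we get $v>0$ if $d_k>0$, and $v=0$ if $d_k<0$.

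By \eqref{ind2}, $|d_k-d_0|\le C_1\ve$ as long as the construction continues. If it never stops, then $d_k\to0$. So if $|d_0|>C_1\ve$, it stops at some $k$ for which $d_k$ has the sign of $d_0=\ell(0)$. This proves (i).

\medskip\noindent\emph{Step 3: proof of \textup{(ii)}.} If $0\in\Gamma(v)$, then by Step 2 the construction never stops. Summing \eqref{ind2} from $k$ to infinity gives $|d_k|\le C\mu_kr_k$. Hence \eqref{ind1} remains true, with a larger constant, if we drop the constant term of $\ell^k$. Put $\ell_r(x')=\langle\nabla\ell^k,x'\rangle$ for $r_{k+1}<r\le r_k$. Then \eqref{incr} and \eqref{close} follow.
\end{proof}

\begin{cor}\label{C:flat}
There are $\ve_2,C>0$ with the following property. Let $v\in\cS(\mu)$ with $\ve:=\mu(1)\le\ve_2$ and $\|v-h_\ell\|_1\le\ve$, where $|\nabla\ell|=1$ and $\ell(0)=0$. Then, for $z\in B'_{1/4}$, we have $v(z)>0$ if $\ell(z)\ge C\ve$, and $v(z)=0$ if $\ell(z)\le-C\ve$.
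\end{cor}

\begin{proof}
We have $T_z=I+O(\ve)$, and $h_\ell$ is Lipschitz in $B_1$. Hence $\hat v(x)=2^{3/2}v_z(x/2)$ satisfies
\begin{equation}\label{recenter}
\hat v\in\cS(C\mu),\qquad\|\hat v-h_{2\ell(z)+\ell}\|_1\le C\ve.
\end{equation}
Apply Proposition~\ref{P:iter}(i) to $\hat v$, with $C\mu$ in place of $\mu$.
\end{proof}

We also need a standard geometric fact.

\begin{lemma}\label{L:geom}
Let $E$ be $\om$-flat at $x_0$, where $\om$ is admissible and $\om_1(r)=\int_0^r\om(t)\,dt/t$ is finite. Then, near $x_0$ and after a rotation, $E$ is the subgraph of a $C^1$ function whose gradient has modulus of continuity $C\om_1$. Here $C$ depends on $E$.
\end{lemma}

\begin{proof}
Comparing \eqref{flat} in two overlapping balls gives $|\nu_{y,r}-\nu_{z,t}|\le C\om(r)$ for $|y-z|\le r/2$ and $r/2\le t\le r$. Thus $\nu_y=\lim_{r\to0}\nu_{y,r}$ exists. For $y,z\in\D E$ near $x_0$,
\[
|\nu_y-\nu_z|\le C\om_1(|y-z|),\qquad|\langle z-y,\nu_y\rangle|\le C|y-z|\,\om_1(|y-z|).
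\]
Rotate so that $\nu_{x_0}=e_{n-1}$. By these inequalities, a short segment parallel to $e_{n-1}$ and close to $x_0$ meets $\D E$ at most once. By \eqref{flat}, we can choose such segments to start in $E$ and end outside $E$. So $E$ is a subgraph, and the two inequalities give the regularity.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:G}\textup{(a)} and~\ref{T:H}\textup{(a)}]
Take $v$ from Lemma~\ref{L:red}. Take $\tilde v\in\cS(\mu)$ from Proposition~\ref{P:blow}, with $\ve$ small depending on $n$ and $\beta$. In the setting (G), $\beta=\alpha-\frac12$.

Let $y\in\Gamma(\tilde v)\cap B'_{1/4}$. By \eqref{recenter}, Proposition~\ref{P:iter}(ii) applies to $\hat v(x)=2^{3/2}\tilde v_y(x/2)$. By \eqref{close}, Corollary~\ref{C:flat} then applies to every $\hat v^r$, with $C\mu(r\,\cdot)$ in place of $\mu$. Hence, inside $B'_{r/4}$,
\[
\{\ell_r/a_r\le-Cr\mu(r)\}\subset\Lambda(\hat v)\subset\{\ell_r/a_r\le Cr\mu(r)\}.
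\]
The affine maps that lead back to $u$ have uniformly bounded distortion. So $\Lambda(u)$ is $\mu$-flat at $x_0$. In the setting (H) this means that it is $\om$-flat. In the setting (G), Lemma~\ref{L:geom} shows that it is a $C^{1,\alpha-1/2}$ subgraph.

Finally, \eqref{incr} gives $a_t/a_r\to1$ as $r\to0$, uniformly for $r/2\le t\le r$. Hence $a_r=r^{o(1)}$. By \eqref{close} and Lemma~\ref{L:comp}(b), $\hat v^r-h_{\ell_r/a_r}\to0$ uniformly in $B_{1/2}$. Therefore $\sup_{B'_{r/2}}\hat v$ is comparable to $(a_rr)^{3/2}$, and the vanishing order at $y$ is $3/2$.
\end{proof}

\section{Zygmund regularity for Lipschitz coefficients}\label{S:zyg}

In this section we prove Theorem~\ref{T:Lip}(a). Constants may now depend on $u$. Take $v$ from Lemma~\ref{L:red} with $\om(r)=r$, so that $F=0$.

The results of Section~\ref{S:flat} apply with $\om(r)=r^{3/4}$. After a rotation, $\Lambda(v)$ is near $x_0$ the subgraph of a function $g\in C^{1,3/4}$. Moreover, by \eqref{incr}, at every nearby $y\in\Gamma(v)$ the vectors $\nabla\ell_r$ converge at the rate $r^{3/4}$ to a vector of length comparable to one. So by \eqref{close} there are an orthogonal map $\Theta_y$ of the thin space and a number $c_y\in[C^{-1},C]$ such that
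\[
V_y(x)=c_y\,v(y+T_y\Theta_yx)
\]
satisfies
\begin{equation}\label{first}
\|V_y-h\|_r\le Cr^{9/4}\quad\text{for small }r,
\end{equation}
uniformly in $y$. The coefficients of $V_y$ differ from $I$ by at most $C|x|$. We put $V_{y,r}(x)=r^{-3/2}V_y(rx)$.

\begin{lemma}\label{L:second}
For small $r$ there is $Q=Q_{y,r}\in\cP_2$ such that
\[
\|V_{y,r}-h-Q\|_1\le Cr,\qquad\|Q\|_1\le Cr^{3/4},\qquad\tau Q(0)=0.
\]
\end{lemma}

\begin{proof}
Let $r_j=2^{-j}r_0$, with $r_0$ small and fixed. Apply Proposition~\ref{P:lin} to $V_{y,4r_j}$, with $\delta=Cr_j$ and $\ve=Cr_j^{3/4}$. Then $\ve^{4/3}\le Cr_j$. We obtain $W_j\in\cL(B_{r_j})$ with
\[
|W_j|\le Cr_j^{9/4},\qquad\|V_y-h-W_j\|_{r_j}\le Cr_j^{5/2}.
\]
By subharmonicity, $Z_j=W_{j+1}-W_j$ satisfies $|Z_j|\le Cr_j^{5/2}$ in $B_{r_j/4}$. Hence (K3) gives
\[
|Z_j-\Pi_2Z_j|\le Cr_j^{-1}|x|^{7/2}\ \text{ in }B_{r_j/8},\qquad|\tau\Pi_2Z_j(0)|\le Cr_j^2.
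\]
It also gives $|\tau\Pi_2W_j(0)|\le Cr_j^{7/4}\to0$. Sum the first estimate over $j<k$, adding (K3) for $W_0$, and sum the second over $j\ge k$. This yields
\[
|W_k-\Pi_2W_k|\le Cr_k^{-1}|x|^{7/2}\ \text{ in }B_{r_k/8},\qquad|\tau\Pi_2W_k(0)|\le Cr_k^2.
\]
Choose $k$ with $r_k/16<r\le r_k/8$, and let $Q_0=\Pi_2W_k-\tau\Pi_2W_k(0)\,U$. Then $\|V_y-h-Q_0\|_r\le Cr^{5/2}$. We take $Q(x)=r^{-3/2}Q_0(rx)$. The bound on $\|Q\|_1$ follows from \eqref{first}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Lip}\textup{(a)}]
Fix $y\in\Gamma(v)$ near $x_0$ and a small $r$. Write $V=V_{y,r}$, $Q=Q_{y,r}$ and $\ve=r^{3/4}$, and note that $\ve^{3/2}\le r$.

\medskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{quadric}
\big|z_{n-1}+\tfrac23\tau Q(z'')\big|\le Cr\quad\text{for all }z\in\Gamma(V)\cap B'_{1/4}.
\end{equation}
Let $\bar y=y+rT_y\Theta_yz\in\Gamma(v)$ and $\bar Q=Q_{\bar y,r}$. Then $V(x)=c\,V_{\bar y,r}(L(x-z))$, where $c=c_y/c_{\bar y}$ and
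\[
L=\Theta_{\bar y}^{-1}T_{\bar y}^{-1}T_y\Theta_y=\Theta+O(r),\qquad\Theta=\Theta_{\bar y}^{-1}\Theta_y.
\]
Let $\ell(x')=c^{2/3}\langle\Theta(x'-z),e_{n-1}\rangle$, so that $c\,h(L(x-z))=h_\ell(x)+O(r)$ in $B_{1/2}$. Lemma~\ref{L:second}, applied at $y$ and at $\bar y$, gives
\begin{equation}\label{two}
\big\|h+Q-h_\ell-c\,\bar Q(L(\cdot-z))\big\|_{1/2}\le Cr.
\end{equation}

In particular $\|h_\ell-h\|_{1/2}\le C\ve$, and (K1) gives $|h_\ell-h|\le C\ve$ in $B_{1/4}$. On $B'_{1/16}(e_{n-1}/8)$ this reads $|(\ell^+)^{3/2}-x_{n-1}^{3/2}|\le C\ve$. So the affine function $m=\ell-x_{n-1}$ satisfies $[m]\le C\ve$. It follows that $c=1+O(\ve)$, that $z_{n-1}=-m(z)=O(\ve)$, and that $\Theta=\Theta_1+O(\ve)$ for an orthogonal map $\Theta_1$ of the variables $x''$ alone.

The function $\tilde Q(x)=\bar Q(\Theta_1(x-z''))$ belongs to $\cP_2$, and $\tau\tilde Q(z'')=0$. The $C^{0,1/2}(B_1)$ norm of $\bar Q$ is at most $C\ve$. Hence $c\,\bar Q(L(x-z))=\tilde Q(x)+O(\ve^{3/2})$ in $B_{1/2}$. Combining this with \eqref{tangent} and \eqref{two}, we find
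\[
\|Q-h'[m]-\tilde Q\|_{1/2}\le Cr.
\]
The function on the left lies in the finite-dimensional space $\cP_2$. We may therefore apply $\tau$ and evaluate at $z''$, which gives $|\tau Q(z'')-\frac32m(z'',0)|\le Cr$. Finally, $m(z'',0)=m(z)+O(\ve|z_{n-1}|)=-z_{n-1}+O(\ve^2)$. This proves \eqref{quadric}.

\medskip\noindent\emph{Step 2.} We return to the original coordinates. Let
\[
\lambda(x')=\langle(T_y\Theta_y)^{-1}(x'-y),e_{n-1}\rangle.
\]
By \eqref{quadric}, there is a quadratic polynomial $q$ with $|q|+r|\nabla q|\le Cr\ve$ on $B_r'(y)$ such that
\begin{equation}\label{quadric2}
|\lambda+q|\le Cr^2\quad\text{on }\Gamma(v)\cap B'_{r/C}(y).
\end{equation}
Since $\lambda$ does not depend on $r$, the plane $\{\lambda=0\}$ is tangent to $\Gamma(v)$ at $y$. So it is the graph of the first order Taylor polynomial $g_1$ of $g$ at $y''$. Consequently $\lambda(x'',g(x''))=\gamma\,(g-g_1)(x'')$ for a constant $\gamma$ with $|\gamma|\ge C^{-1}$.

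For $|x''-y''|\le r/C$ we have $|g-g_1|\le Cr^{7/4}$, and hence $q(x'',g)=q(x'',g_1)+O(r^{5/2})$. Now \eqref{quadric2} shows that, on this ball, $g$ is within $Cr^2$ of the quadratic polynomial $g_1-\gamma^{-1}q(x'',g_1)$. As $y$ and $r$ are arbitrary, $g\in\cC^2_*$.
\end{proof}

\section{Solutions with a prescribed free boundary}\label{S:conv}

In this last section we prove the converse statements. Let $E\subset\R^{n-1}$ be vanishing Reifenberg flat at $0$. Put $\Gamma=\D E$ and $\sd(x)=\operatorname{dist}(x,\Gamma)$ for $x\in\R^n$. We work in the closed upper half-space, within a small ball of radius comparable to $R$. Constants may depend on $E$.

Choose points $x_j\notin\Gamma$ with $(x_j)_n\ge0$, and put
\[
r_j=\sd(x_j),\qquad D_j=B_{r_j/10}(x_j)\cap\{x_n\ge0\}.
\]
By Whitney's construction, we can arrange that the balls $B_{r_j/100}(x_j)$ are disjoint and that there is a partition of unity $\{\eta_j\}$ on $\overline{B^+_{2R}}\setminus\Gamma$ with
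\[
\operatorname{supp}\eta_j\subset D_j,\qquad|\nabla^m\eta_j|\le C_mr_j^{-m},\qquad\D_n\eta_j=0\ \text{ on }\{x_n=0\}.
\]
The last property is obtained by symmetrizing in $x_n$.

Let $y_j\in\Gamma$ be a point nearest to $x_j$, and let $\ell_j(x')=\langle x'-y_j,\nu_{y_j,10r_j}\rangle$. By \eqref{flat},
\begin{equation}\label{dist}
|\ell_j(x')+ix_n|=\sd(x)+o(r_j)\quad\text{in }B_{2r_j}(y_j).
\end{equation}
Moreover, a thin point of this ball with $\sd\ge r_j/2$ lies in $E$ if and only if $\ell_j<0$ there.

\begin{dfn}
Let $\sigma$ be nondecreasing, with $\sigma(0+)=0$ and $\sigma(2r)\le C\sigma(r)$. Smooth functions $v_j$ on $D_j$ are \emph{local models with modulus $\sigma$} if the following hold for all $m\ge0$.
\begin{itemize}
\item[(M1)] $|\nabla^m\Delta v_j|\le C_m\sigma(r_j)r_j^{-1/2-m}$ on $D_j$.
\item[(M2)] $|\nabla^m(v_j-v_k)|\le C_m\sigma(r_j)r_j^{3/2-m}$ on $D_j\cap D_k$.
\item[(M3)] $|\nabla^m(v_j-h_{\ell_j})|=o(r_j^{3/2-m})$ on $D_j$, as $r_j\to0$.
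\item[(M4)] On the thin space, $v_j=0$ where $\ell_j<0$, and $\D_nv_j=0$ where $\ell_j>0$.
\end{itemize}
\end{dfn}

\begin{lemma}[Gluing]\label{L:glue}
Suppose that local models with modulus $\sigma$ exist. Then, for small $R$, there are a function $V\in C^1(\overline{B_R^+})$ and a continuous vector field $G$, both smooth off $\Gamma$, with the following properties.
\begin{itemize}
\item[(a)] $\div(\nabla V+G)=0$ in $B_R^+$, $G=0$ on $B_R'$, and $|\nabla^mG|\le C_m\sigma(\sd)\,\sd^{1/2-m}$.
\item[(b)] $C^{-1}\sd^{1/2}\le|\nabla V|\le C\sd^{1/2}$ and $|\nabla^2V|\le C\sd^{-1/2}$.
\item[(c)] On $E\cap B_R'$ we have $V=0$ and $\D_nV\le0$. On $B_R'\setminus E$ we have $\D_nV=0$ and $C^{-1}\sd^{3/2}\le V\le C\sd^{3/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v=\sum_j\eta_jv_j$. On $D_k$ we have $v=v_k+\sum_j\eta_j(v_j-v_k)$. So (M1) and (M2) give
\[
|\nabla^m\Delta v|\le C_m\sigma(\sd)\,\sd^{-1/2-m}.
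\]
By (M4), on the thin space $v=0$ in $E\setminus\Gamma$, and $\D_nv=0$ outside $E$.

We next write $\Delta v$ as a divergence. For each $j$ with $D_j\cap B_R\neq\emptyset$, put $f_j=\eta_j\Delta v$. Use cylindrical coordinates $\ell_j+ix_n=\varrho e^{i\theta}$, $0\le\theta\le\pi$, and let $e_\theta$ be the angular unit vector. Fix $\chi\in C^\infty([0,\pi])$ that vanishes near $0$ and satisfies $\chi(\pi)=0$ and $\chi'(\pi)=-1$. Define
\[
X_j=-\varrho\Big(\int_0^\theta f_j\,d\theta'\Big)e_\theta,\qquad\psi_j=\varrho^2\chi(\theta)\int_0^\pi f_j\,d\theta'.
\]
Then $\div X_j=-f_j$. On the thin space, $\psi_j=0$ and $\nabla\psi_j=X_j$, and both vector fields vanish where $\theta=0$. Moreover,
\[
|\nabla^m\psi_j|+r_j|\nabla^mX_j|\le C_m\sigma(r_j)r_j^{3/2-m}.
\]
Both $\psi_j$ and $X_j$ are supported in the set obtained by rotating $D_j$ about $\{\varrho=0\}$. By \eqref{dist}, this set lies in $B_{2r_j}(y_j)\cap\{r_j/2\le\sd\le2r_j\}$. So these supports have bounded overlap. Put
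\[
V=v+\sum_j\psi_j,\qquad G=\sum_j(X_j-\nabla\psi_j),
\]
and extend both by zero on $\Gamma$. Then (a) holds.

By (M2), (M3) and the bound on $\psi_j$, we have $|\nabla^m(V-h_{\ell_j})|=o(r_j^{3/2-m})$ on $D_j$ for $m\le2$. For small $R$, this gives (b), the $C^1$ regularity of $V$, and the inequalities in (c). The equalities in (c) hold for $v$, and adding the $\psi_j$ preserves them.
\end{proof}

\begin{lemma}\label{L:models}\mbox{}
\begin{itemize}
\item[(a)] If $E$ is $\om$-flat at $0$, with $\om$ admissible, then there are local models with modulus $\om$.
\item[(b)] If $E$ is the subgraph of $g\in\cC^s_*$, $s>1$, then there are local models with modulus $r^{s-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take $v_j=h_{\ell_j}$. Only (M2) needs a proof. If $D_j\cap D_k\ne\emptyset$, then \eqref{flat} gives $|\ell_j-\ell_k|\le Cr_j\om(r_j)$ on $B'_{r_j}(y_j)$. Away from its edge, a profile depends smoothly on $x\in\{x_n\ge0\}$ and on $\ell$. So (M2) follows by scaling.

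\medskip
(b) \emph{Step 1: a formal solution.} Let $d(x')$ be smooth, with $|\nabla d|=1$. For integers $a,b\ge0$ put
\[
\xi=d+ix_n,\qquad M_{a,b}=\Re\big(\xi^{a+1/2}\,\bar\xi^{\,b}\big).
\]
On the thin space, $M_{a,b}=0$ where $d<0$, and $\D_nM_{a,b}=0$ where $d>0$. For $a\ge1$ and $c=c(x')$, a direct computation gives
\begin{multline}\label{formal}
\Delta(cM_{a,b})=4(a+\tfrac12)b\,c\,M_{a-1,b-1}+(\Delta c)M_{a,b}\\
+\big(c\,\Delta d+2\langle\nabla c,\nabla d\rangle\big)\big((a+\tfrac12)M_{a-1,b}+bM_{a,b-1}\big),
\end{multline}
where the terms with the factor $b$ are absent if $b=0$.

Give a derivative of $d$ of order $m\ge1$ the weight $m-1$. By an \emph{error of order $a+b$} we mean a term $cM_{a,b}$ in which $c$ is a polynomial in the derivatives of $d$, homogeneous of weight $a+b+1$. Thus $\Delta M_{1,0}=\frac32(\Delta d)M_{0,0}$ is an error of order $0$. By \eqref{formal}, the Laplacian of
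\[
-\frac{c\,M_{a+1,b+1}}{4(a+\frac32)(b+1)}
\]
cancels the error $cM_{a,b}$ and creates only errors of higher order. After finitely many such corrections we obtain a universal expression
\[
v[d]=M_{1,0}+\sum_{a,b\ge1}c_{a,b}M_{a,b},
\]
in which $c_{a,b}$ has weight $a+b-1$, and $\Delta v[d]$ is a finite sum of errors of order at least $s$. Because of the weights, $v[r^{-1}d(r\,\cdot)](x)=r^{-3/2}v[d](rx)$.

\medskip\noindent\emph{Step 2: the models.} Let $P_j$ be a polynomial of degree at most $\lfloor s\rfloor$ with $|g-P_j|\le Cr_j^s$ on the ball of radius $10r_j$ about $y_j''$. Put $L_j=\log(1/r_j)$. Comparing the approximating polynomials on dyadic balls, we find on this ball
\[
|\nabla P_j|\le C,\qquad|\nabla^mP_j|\le CL_j\quad(m\ge2).
\]
If $D_j\cap D_k\ne\emptyset$, we also have $|\nabla^m(P_j-P_k)|\le Cr_j^{s-m}$ there.

Let $d_j$ be the signed distance in $\R^{n-1}$ to the graph of $P_j$, positive above the graph. After a dilation by the factor $L_j$ this graph has bounded derivatives. Hence
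\begin{equation}\label{dj}
|\nabla^md_j|\le C_mL_j^{m-1}\quad\text{in }B'_{2r_j}(y_j),\qquad m\ge1.
\end{equation}
After a dilation by the factor $1/r_j$, the graphs of $P_j$ and $P_k$ are close to hyperplanes of bounded slope, and their coefficients differ by $O(r_j^{s-1})$. By the implicit function theorem, the signed distance depends smoothly on the point and on these coefficients. Hence, for all $m\ge0$,
\begin{equation}\label{djk}
|\nabla^m(d_j-d_k)|\le C_mr_j^{s-m}\ \text{ on }D_j\cap D_k,\qquad|\nabla^m(d_j-\ell_j)|=o(r_j^{1-m})\ \text{ on }D_j.
\end{equation}

Take $v_j=v[d_j]$. On $D_j$, the quantity $|d_j+ix_n|$ is comparable to $r_j$. By \eqref{dj}, an error of order $N\ge s$ is $O(L_j^{N+1}r_j^{N+1/2})=O(r_j^{s-3/2})$, and each derivative costs at most a factor $C/r_j$. This is (M1). At unit scale, $v[d]$ is a smooth function of $x_n$ and of finitely many derivatives of $d$. So (M2) and (M3) follow from \eqref{djk} and the scaling property of $v[d]$. Finally, (M4) holds for each term $c_{a,b}M_{a,b}$ and for $M_{1,0}$.
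\end{proof}

We now turn $V$ into a solution. By Lemma~\ref{L:glue},
\begin{equation}\label{ibp}
\int_{B_R^+}\langle\nabla V+G,\nabla\phi\rangle=-\int_{B_R'}\phi\,\D_nV\ge0
\end{equation}
for every $\phi$ with compact support in $B_R$ and $V+\phi\ge0$ on $B_R'$. The zero set of $V$ in $B_R'$ is $E\cap B_R'$. By Lemma~\ref{L:glue}(c) and the flatness of $E$, the vanishing order is $3/2$ at every point of $\Gamma\cap B_R'$.

For a vector $p\ne0$, define the symmetric matrix
\[
\mathcal A(G,p)=I+\frac{G\otimes p+p\otimes G}{|p|^2}-\frac{\langle G,p\rangle}{|p|^4}\,p\otimes p.
\]
It satisfies $\mathcal A(G,p)\,p=p+G$.

We will also use the following observation. Suppose that a function $H$ on $B_R^+$ satisfies
\begin{equation}\label{modulus}
|H|+\sd\,|\nabla H|\le C\vartheta(\sd),
\end{equation}
where $\vartheta$ is nondecreasing and $\vartheta(r)/r$ is nonincreasing. Then $H$ has modulus of continuity $C\vartheta$. Indeed, one uses the gradient bound if $|x-y|\le\sd(x)/2$, and the bound on $|H|$ otherwise.

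\begin{proof}[Proof of Theorems~\ref{T:H}\textup{(b)} and~\ref{T:Lip}\textup{(b)}]
Use Lemma~\ref{L:models}(a) with $\sigma=\om$ in the first case, and Lemma~\ref{L:models}(b) with $s=2$ and $\sigma(r)=r$ in the second. Put $A=\mathcal A(G,\nabla V)$ off $\Gamma$, and $A=I$ on $\Gamma$. By Lemma~\ref{L:glue}(a) and (b), $H=A-I$ satisfies \eqref{modulus} with $\vartheta=\sigma$. So $A$ has modulus of continuity $C\sigma$, and it is uniformly elliptic for small $R$. Since $A\nabla V=\nabla V+G$, \eqref{ibp} says that $V$ solves the boundary problem with $\vf=0$ and $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:f}]
Use Lemma~\ref{L:models}(b), and put $f=\Delta V=-\div G$. By Lemma~\ref{L:glue}(a), $|\nabla^mf|\le C_m\sd^{s-3/2-m}$. So $f$ is bounded. If $s-\frac32=k+\gamma$, then the derivatives of $f$ up to order $k$ tend to zero at $\Gamma$, and $H=\nabla^kf$ satisfies \eqref{modulus} with $\vartheta(r)=r^\gamma$. Hence $f\in C^{k,\gamma}(\overline{B_R^+})$. Since $G=0$ on $B_R'$, \eqref{ibp} says that $V$ solves the boundary problem with $A=I$ and right-hand side $f$.
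\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:H}]
Part (i) follows directly from Theorem~\ref{T:H}. Part (ii) follows from Theorem~\ref{T:H} and Lemma~\ref{L:geom}, because a $C^{1,\alpha}$ subgraph is $r^\alpha$-flat. The same two results give the sufficiency of the Dini condition in (iii).

Suppose now that $\Omega(t)=\int_t^1\om(r)\,dr/r\to\infty$ as $t\to0$, and let
\begin{equation}\label{example}
g(x'')=x_1\sin\Omega(|x_1|).
\end{equation}
The graph of $g$ has no tangent plane at $0$. By Theorem~\ref{T:H}(b), it suffices to check that the subgraph of $g$ is $\om$-flat. Regard $g$ as a function of $t=x_1$, on an interval $|t-t_0|\le r$. If $|t_0|<2r$, then
\[
|g(t)-t\sin\Omega(r)|\le|t|\,\om(3r)\,\big|\log(r/|t|)\big|\le Cr\om(r).
\]
If $|t_0|\ge2r$, then $g'(t)=\sin\Omega(|t|)-\om(|t|)\cos\Omega(|t|)$ oscillates by at most $C\om(r)$ on the interval. Here we use that $\om(t)/t$ is nonincreasing, so that $\om$ is also subadditive. In both cases $g$ is within $Cr\om(r)$ of an affine function.
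\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:G}\textup{(b)} and \textup{(c)}]
For (b), the subgraph of $g$ is $\sigma$-flat with $\sigma(r)=r^{\alpha-1/2}$. For (c), take an admissible modulus $\sigma$ that fails the Dini condition, and let $E$ be the subgraph of the function \eqref{example} built from $\om=\sigma$. In both cases Lemmas~\ref{L:models}(a) and~\ref{L:glue} provide $V$ and $G$. Extend $V$ evenly, extend $G$ by $G(\sR x)=\sR G(x)$, and put
\[
u=V+x_n,\qquad A=\mathcal A(G,\nabla u)\quad\text{in }B_R^\pm.
\]
For small $R$ we have $\frac12\le|\nabla u|\le2$. So, in each half-ball, $H=A-I$ satisfies
\[
|H|+\sd\,|\nabla H|\le C\sigma(\sd)\,\sd^{1/2}.
\]
Since $G=0$ on $B_R'$, the matrix $A$ extends continuously by $I$ across the thin space. By \eqref{modulus}, $A\in C^{0,\alpha}(B_R)$ in case (b), and $A\in C^{0,1/2}(B_R)$ in case (c).

We have $A\nabla u=\nabla V+G+e_n$, and the constant field $e_n$ does not contribute to \eqref{VI}. So \eqref{ibp} and its reflection show that $u$ solves the interior problem with $\vf=0$ and $f=0$. Since $u=V$ on the thin space, $u$ realizes $E$.
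\end{proof}

\end{document}
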